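# Unitary extension of Laurent polynomial matrices, and compactly supported orthonormal wavelets in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every compactly supported orthonormal scaling function for dyadic dilation, in any dimension, has a set of compactly supported orthonormal wavelets. In two variables we solve the underlying unitary extension problem completely. We also prove that every nonnegative trigonometric polynomial in two variables is a sum of two Hermitian squares.

## 1. The problem and the results

Let $\mathbb F=\mathbb R$ or $\mathbb C$, and let $R_d=\mathbb F[z_1^{\pm1},\dots,z_d^{\pm1}]$. The involution $*$ inverts the variables, conjugates coefficients and transposes matrices. On the torus $\mathbb T^d$ it is the usual adjoint. We write $|v|^2=v^*v$ and call a square matrix $U$ *unitary* if $U^*U=I$. For a rational matrix, $H\ge0$ means that $H$ is positive semidefinite on $\mathbb T^d$ wherever it is defined.

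**Unitary extension problem.** Suppose $V\in R_d^{n\times k}$ and $V^*V=I$. Does $V$ consist of the first $k$ columns of a unitary matrix over $R_d$?

The case $k=1$, $n=2^d$ is the step from a compactly supported orthonormal scaling function to compactly supported orthonormal wavelets.

### Previous results

- **Extension.** The answer is yes for $d=1$ [LLS], and for $n-k=1$ by taking cofactors. There are explicit formulas for symmetric dyadic masks when $d\le3$ [RS], and for a column with a zero entry [Sk]. For general data, earlier constructions give up compact support [JS], give up orthogonality (see [Pa]), or use extra generators [La, Sk]. Skopina [Sk] records the general problem as open. I know of no earlier solution even for $d=2$, $n=4$, $k=1$.
- **Wannier bases.** Sathe, Harper and Roy [SHR] proved that the range of a finite-range projection has a compactly supported orthonormal basis when $d=1$, and for nearest-neighbour projections when $d>1$. They leave the general case open.
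- **Two-variable factorization.** Scheiderer [Sch] proved that a nonnegative trigonometric polynomial in two variables is a sum of squares. Dritschel, Klep, McCullough and Volčič [DKMV] proved the matrix version $H=G^*G$ in 2026. Neither theorem bounds the number of squares.
- **Pythagoras numbers.** The Pythagoras number of a ring is the least $p$ such that every sum of squares is a sum of $p$ squares. It is finite for real affine curves and infinite for $\mathbb R[x,y]$ [CDLR]. It is also infinite for many other surfaces [BK, OSZ]. I know of no earlier finite example among affine surfaces with Zariski-dense real points.

### New results

**Theorem 1.** *The unitary extension problem has a positive answer in each of these cases:*

- (a) $d\le2$;
- (b) $d=3$ *and* $n-k\ge6$;
- (c) $d$ *is arbitrary and* $n-k\ge 2^{d-1}+d+2$.

**Corollary 2.** *Let $\varphi$ be a compactly supported orthonormal scaling function of a multiresolution analysis of $L^2(\mathbb R^d)$ with integer dilation matrix $M$. Assume $d\le2$ or $|\det M|\ge2^d$. Then this multiresolution analysis has $|\det M|-1$ compactly supported orthonormal wavelets. They are finite combinations of the functions $\varphi(Mx-j)$, and they can be chosen real if $\varphi$ is real.*

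In particular, this settles the dyadic case $M=2I$ in every dimension.

**Theorem 3.** *Let $H\in M_n(R_d)$ with $H\ge0$. Then $H=G^*G$ for a square matrix $G\in M_n(R_d)$ in each of these cases:*

- (a) $d=2$ *and* $\det H=|p|^2$ *for some nonzero* $p\in R_2$;
- (b) $d=3$, $n\ge6$ *and* $H\in GL_n(R_3)$.

**Corollary 4.**

1. *Every $H\ge0$ in $M_n(R_2)$ equals $G^*G$ with $G\in R_2^{(n+1)\times n}$, and $n+1$ is optimal. In particular, every $f\ge0$ in $R_2$ equals $|g_1|^2+|g_2|^2$.*
2. *The ring $\mathbb R[x_1,y_1,x_2,y_2]/(x_1^2+y_1^2-1,\ x_2^2+y_2^2-1)$ has Pythagoras number $4$.*
3. *Let $P=P^*=P^2\in M_n(R_d)$, where either $d=2$, or $d=3$ and $\operatorname{rank}P\ge6$. Then $P=\Psi\Psi^*$ with $\Psi$ over $R_d$ and $\Psi^*\Psi=I$. Thus $P$ has a compactly supported orthonormal Wannier basis, with no enlargement of the unit cell.*

For $d\ge3$, I do not settle the values $n-k\ge2$ below the thresholds in Theorem 1. No degree bounds are claimed.

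### Method

The strategy resembles the "local modes construction + patching-up" procedure of Hou, Li and Zhang [HLZ]. To find a sparse factor of a positive semidefinite matrix, they factor it on patches. Each local factor is unique up to a unitary rotation, and they choose the rotations so that the pieces glue.

Here "sparse" means having finitely many Fourier coefficients. In §§3–5 the patches are Zariski open sets, and the rotations cancel the poles of a local factor. In §6 the patches are the orthants of a large box, and mutually orthogonal local modes decouple them.

The proofs borrow three classical ideas: the Eichler–Kneser use of strong approximation, the Cassels–Pfister–Harder removal of one variable from denominators, and exact correction of an approximate solution by contraction.

## 2. Tools

We use the following published results.

**(T1)** Finitely generated projective $R_d$-modules are free [Sw].

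**(T2)** For a field $k$, the group $SL_n(k[z_1^{\pm1},\dots,z_m^{\pm1}])$ is generated by elementary matrices $e_{ij}(c)$ if $m\le1$ (Euclid's algorithm) or $n\ge3$ [Su].

**(T3)** (Fejér–Riesz.) Every $f\ge0$ in $\mathbb F[w^{\pm1}]$ equals $|\alpha|^2$ with $\alpha\in\mathbb F[w]$. Hence every $f\ge0$ in $\mathbb F(w)$ equals $|\alpha|^2$ with $\alpha\in\mathbb F(w)$. For a strictly positive Laurent polynomial $f$, one can take the polynomial given for $|w|<1$ by
$$\alpha(w)=\exp\Big(\frac1{4\pi}\int_0^{2\pi}\frac{e^{i\theta}+w}{e^{i\theta}-w}\log f(e^{i\theta})\,d\theta\Big).$$

**(T4)** (Birkhoff; see [HM].) For a field $k$, every element of $GL_n(k[z^{\pm1}])$ equals $H_-\operatorname{diag}(z^{\nu_i})H_+$ with $H_+\in GL_n(k[z])$ and $H_-\in GL_n(k[z^{-1}])$.

**(T5)** Over a field of transcendence degree $e\le2$ over $\mathbb R$, an $(e+1)$-fold Pfister form with signature zero at every ordering is hyperbolic. This combines Pfister's local–global principle with the torsion-freeness of $I^{e+1}$ in the Witt ring [EL, Lam].

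**Lemma 5.** *Let $k=\mathbb F(z_1,\dots,z_{d-1})$ and $z=z_d$. Suppose $H\in GL_n(k[z^{\pm1}])$ and $H\ge0$. Then there is $Y\in GL_n(k[z])$ with*
$$HY\in I+z^{-1}M_n(k[z^{-1}]).$$
*The matrix $Y^*HY$ is independent of $z$.*

*Proof.* Apply (T4). The determinant of $H$ is a Hermitian unit, so it lies in $k$. Thus $\sum\nu_i=0$.

Suppose $\nu_i<0$, and put $x=H_+^{-1}e_i$. Then $x^*Hx$ is Hermitian and lies in $z^{-1}k[z^{-1}]$, so it vanishes. This is impossible, because $H$ is positive definite almost everywhere on the torus.

Hence all $\nu_i=0$, and $Y=H_+^{-1}H_-(\infty)^{-1}$ works. Finally, $Y^*HY$ is Hermitian and polynomial in $z^{-1}$, so it is independent of $z$. ∎

Write $\mathcal F=\mathbb F(z_1,z_2)$.

**Lemma 6.**

- (a) *A nondegenerate nonnegative Hermitian form over $\mathcal F$ of dimension at least $2$ represents every nonzero $f\ge0$ in $\mathcal F$.*
- (b) *Let $q\in R_2$ be prime, with $(q^*)=(q)$ and no zeros on $\mathbb T^2$. Then every Hermitian element of $\operatorname{Frac}(R_2/q)$ has the form $\lambda\lambda^*$.*

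*Proof.* Let $L$ be the field in question and $L_0$ its fixed field. The involution is nontrivial, since otherwise $z_1^2=z_2^2=1$ in $L$. So $L=L_0(\sqrt\delta)$, and $\langle1,-\delta\rangle$ is the norm form. If $\delta<0$ in an ordering of $L_0$, then $(z_1,z_2)$ is a point of the torus over the real closure of that ordering.

(b) By Tarski's transfer principle, such an ordering would give a zero of $q$ on $\mathbb T^2$. So $\delta$ is positive in every ordering. By (T5), $\langle1,-\delta\rangle\otimes\langle1,-a\rangle$ is hyperbolic for every $a\in L_0^\times$. Hence $a$ is a norm.

(a) After diagonalizing and dividing by $f$, it suffices to show that $a|x|^2+b|y|^2$ represents $1$ when $a,b\ge0$ are nonzero. By transfer, $a>0$ in each ordering with $\delta<0$. Put $\phi=\langle1,-\delta\rangle\otimes\langle1,ab\rangle$. Then $\phi\otimes\langle1,-a\rangle$ has signature zero at every ordering, so it is hyperbolic. Therefore $\langle1,-\delta\rangle\otimes\langle a,b\rangle\cong a\phi\cong\phi$, which represents $1$. ∎

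## 3. Patching by a unitary rotation

Put $w=z_1$, $K=\mathbb F(w)$ and $S=K[z_2^{\pm1},\dots,z_d^{\pm1}]$.

**Proposition 7.** *Assume $d=2$ or $n\ge3$. Let $G\in M_n(S)$. Suppose some $g\in GL_n(S)$ satisfies*
$$gG\in M_n(R_d),\qquad G^*g^{-1}\in M_n(R_d).$$
*Then $UG\in M_n(R_d)$ for some unitary $U\in M_n(S)$.*

*Proof.* The product $G^*G$ lies in $M_n(R_d)$, so $G$ is bounded on the torus. Its coefficients in $K$ therefore have no poles on $|w|=1$. Choose a nonconstant $h\in\mathbb F[w]$ with all roots in $0<|w|<1$, such that every pole of these coefficients in $\mathbb C^\times$ is a root of $hh^*$.

Let $D=\mathbb F[w^{\pm1},1/(hh^*)]$, and let $O\subset K$ be the ring of functions regular at the roots of $h$. Then $h^*\in O^\times$, and
$$f\in D,\quad f\in O,\quad f^*\in O\quad\Longrightarrow\quad f\in\mathbb F[w^{\pm1}].\tag{1}$$

Let $S_D,S_O\subset S$ be the subrings with coefficients in $D$ and $O$. The sets $h^NS_O$ define a ring topology on $S$. Let $\mathcal U$ be the set of $\gamma\in GL_n(S)$ for which there are unitary $U_j\in M_n(S_D)$ with $U_j\to\gamma$ and $U_j^{-1}\to\gamma^{-1}$. This is a group containing the permutation matrices and the diagonal matrices of monomials.

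**Step 1: $e_{12}(c)\in\mathcal U$ for every $c\in K$.** We work in the upper left $2\times2$ block. Fix $m\ge0$ with $c\in h^{-m}O$, and let $N\ge1$. Consider the group $\mathcal K$ of matrices $\gamma\in SL_2(K)$ with
$$\gamma_{11},\gamma_{22}\in1+h^{N+m}O,\qquad \gamma_{12}\in h^{-m}O,\qquad \gamma_{21}\in h^{N+2m}O.$$
The map $\gamma\mapsto\gamma_{12}$ is a homomorphism from $\mathcal K$ to the finite-dimensional real vector space $\mathcal V=h^{-m}O/h^NO$. We show that the unitary elements of $\mathcal K\cap M_2(D)$ map onto $\mathcal V$.

For $b\in\mathbb F[w]$ of degree less than $(N+m)\deg h$, put
$$\beta=h^{-m}(h^*)^{N+2m}\,b.$$
The map $b\mapsto\beta$ is a linear isomorphism onto $\mathcal V$. Also, $|\beta|^2=(hh^*)^{N+m}|b|^2$ is a Laurent polynomial. For small $b$, let $\alpha$ be the factor of $1-|\beta|^2$ given by the formula in (T3). Then
$$\begin{pmatrix}1-2|\beta|^2&2\alpha\beta\\-2\alpha^*\beta^*&1-2|\beta|^2\end{pmatrix}$$
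is unitary and belongs to $\mathcal K\cap M_2(D)$.

By that formula, the Taylor coefficients of $\alpha$ at the roots of $h$ depend smoothly on $b$, and $\alpha=1$ when $b=0$. So the map $\beta\mapsto2\alpha\beta$ on $\mathcal V$ has derivative $2\,\mathrm{id}$ at $0$. Its image contains a neighbourhood of $0$, and a subgroup of $\mathcal V$ containing such a neighbourhood is all of $\mathcal V$.

Thus some unitary element of $SL_2(D)$ is congruent to $e_{12}(c)$ modulo $h^NO$. By the adjugate formula, the inverses are congruent too. Now let $N\to\infty$.

**Step 2: conclusion.** Conjugating by permutations and diagonal monomial matrices shows that every elementary matrix over $S$ lies in $\mathcal U$. By (T2), $SL_n(S)\subset\mathcal U$.

The determinant of $g$ is a monomial times an element of $K^\times$. Write this element as $c_0c_1/c_1^*$, where $c_0\in O^\times$ and $c_1$ is a product of integer powers of prime factors of $h$. The scalar $c_1/c_1^*\in D$ is unitary. Hence
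$$g'=\operatorname{diag}(c_0^{-1},1,\dots,1)\,g\in\mathcal U.$$

Both $g'G$ and $G^*g'^{-1}$ have entries in the open subring $S_O$. For a sufficiently close unitary approximation $U$ to $g'$, the same holds for $UG$ and for $G^*U^{-1}=(UG)^*$. Since $UG$ has entries in $S_D$, (1) finishes the proof. ∎

## 4. Two variables

**Proof of Theorem 3(a).** Write $R=R_2$ and $S=K[z_2^{\pm1}]$.

*A factor over $\mathcal F$.* Lemma 6(a) lets us split off unit vectors until $H$ is congruent over $\mathcal F$ to $\operatorname{diag}(1,\dots,1,c)$. The determinant hypothesis makes $c$ a Hermitian square. So $H=G_0^*G_0$ with $G_0\in GL_n(\mathcal F)$.

*A factor over $S$.* The ring $S$ is a principal ideal domain. For an $S$-lattice $\Lambda\subset\mathcal F^n$, let $\Lambda^\#=\{x:x^*\Lambda\subset S\}$. The lattice $\Lambda=G_0S^n$ satisfies $\Lambda\subset\Lambda^\#$. Put $\Lambda_1=\Lambda+(S^n\cap\Lambda^\#)$. By the modular law,
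$$\Lambda_1^\#=\Lambda^\#\cap(S^n+\Lambda)=\Lambda_1.$$
Thus $\Lambda_1=BS^n$ with $B^*B\in GL_n(S)$. By Lemma 5 we can change the basis so that $B^*B\in GL_n(K)$. Gram–Schmidt over $K$ and (T3) then give $B^*B=I$. Since $\Lambda\subset\Lambda_1$, the matrix $G=B^{-1}G_0$ lies in $M_n(S)$, and $G^*G=H$.

*A factor over $R$.* Let $E=R^n\cap G^*S^n$. The module $R^n/E$ embeds in $S^n/G^*S^n$, so it is torsion-free over $\mathbb F[w^{\pm1}]$. Every maximal ideal of $R$ contains a nonzero polynomial in $w$. Hence each nonzero localization of $R^n/E$ at a maximal ideal has depth at least $1$.

The ring $R$ is regular of dimension $2$, so the Auslander–Buchsbaum formula shows that $E$ is projective. By (T1) it is free. It spans $G^*S^n$ over $K$, so $E=G^*CR^n$ for some $C\in GL_n(S)$.

Now $G^*C\in M_n(R)$. The columns of $G^*G$ lie in $E$, so also $C^{-1}G\in M_n(R)$. Proposition 7 with $g=C^{-1}$ gives the required factor $UG$. ∎

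**Proof of Corollary 4(1).** If $\det H\ne0$, apply Theorem 3(a) to $\operatorname{diag}(H,\det H)$ and delete the last column of the factor.

In general, consider the module of rows over $R$ that annihilate $\ker H$. It is the kernel of a map between finitely generated free modules. Since $R$ has global dimension $2$, it is projective, hence free. Let the rows of $X$ be a basis. Over $\mathcal F$ we have $H=X^*H'X$, with $H'\ge0$ nonsingular. The basis property applied to the rows of $H$ shows that $X^*H'$ is over $R$. Applied to the rows of its adjoint $H'X$, it shows that $H'$ is over $R$. Now factor $H'$.

For optimality, take $H=\operatorname{diag}(f,1,\dots,1)$ with $f=5+z_1+z_1^{-1}+z_2+z_2^{-1}$. This $f$ is irreducible, so it cannot equal $|\det G|^2$. ∎

**Proof of Corollary 4(2).** The ring consists of the Hermitian elements of $R_2$ for $\mathbb F=\mathbb C$. Taking real and imaginary parts in $f=|g_1|^2+|g_2|^2$ gives four squares. Its fraction field is isomorphic to $\mathbb R(x,y)$, where three squares do not suffice [CEP]. ∎

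## 5. Three variables

We prove Theorem 3(b). Put $A=R_2$ and $z=z_3$. The determinant of $H$ is a nonnegative Hermitian unit, hence a positive constant. By Theorem 3(a), we may change basis over $A$ so that $H|_{z=1}=I$. Then $\det H=1$.

### Step 1. Local factors

*For every finite set $Z\subset(\mathbb C^\times)^2$ there is $\tau\in A$, positive on $\mathbb T^2$ and nonzero on $Z$, and there is $G\in GL_n(A[1/\tau][z^{\pm1}])$ with $G^*G=H$ and $G|_{z=1}=I$.*

A point of $Z\setminus\mathbb T^2$ gives a maximal ideal $\mathfrak m$ of $A$ with $\mathfrak m\ne\mathfrak m^*$. Choose one member $\mathfrak m$ of each resulting pair. By (T2) over the residue fields and the Chinese remainder theorem, there is $X\in SL_n(A[z^{\pm1}])$ with
$$X\equiv H^{-1}\pmod{\mathfrak m},\qquad X\equiv I\pmod{\mathfrak m^*}$$
for all these pairs. Then $H'=X^*HX$ is congruent to $I$ modulo both $\mathfrak m$ and $\mathfrak m^*$.

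Apply Lemma 5 to $H'=\sum H'_jz^j$, obtaining $Y=\sum_{j=0}^\ell Y_jz^j$. Its coefficients solve the block Toeplitz system
$$\sum_{j=0}^\ell H'_{i-j}Y_j=\delta_{i0}I\qquad(0\le i\le \ell).$$
Let $\tau$ be the determinant of this system. The Toeplitz matrix is positive definite on $\mathbb T^2$ and is the identity on $Z\setminus\mathbb T^2$. So $\tau$ has the stated properties, and $Y$ has coefficients in $A[1/\tau]$.

The determinant $\det Y=\det(H'Y)$ lies in both $\mathcal F[z]$ and $1+z^{-1}\mathcal F[z^{-1}]$, so it equals $1$. Put $W=XY$. Since $W^*HW$ is independent of $z$, it equals $W(1)^*W(1)$. Thus $G=W(1)W^{-1}$ proves the claim.

Apply the claim with $Z=\emptyset$, obtaining $\tau$ and $G_1$. If $\tau$ is a unit, we are done. Otherwise let
$$O=\{a/b:\ a,b\in A,\ b\text{ coprime to }\tau\}.$$
Apply the claim again, with $Z$ containing a zero of each prime factor of $\tau$. This gives a factor $G_2$ over $O[z^{\pm1}]$. The two local factors differ by the rotation
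$$U=G_2G_1^{-1},$$
which is unitary over $\mathcal F[z^{\pm1}]$ and satisfies $U(1)=I$.

### Step 2. Splitting the rotation into small ones

For $v\ne0$ write $\pi_v=vv^*/|v|^2$.

*The matrix $U$ is a product of factors $I+(\omega-1)\pi_v$, where $\omega\in\{-1,z,z^{-1}\}$ and $v\in A^n$ has at most four nonzero entries.*

First ignore the support condition. Since $zI$ is such a product, we may assume $U\in M_n(\mathcal F[z])$. Then $\det U=z^j$ with $j\ge0$. If $j>0$, choose $v\ne0$ with $v^*U(0)=0$. The matrix $(I+(z^{-1}-1)\pi_v)U$ is again polynomial and has smaller $j$. If $j=0$, then $U^*=U^{-1}$ is polynomial in both $z$ and $z^{-1}$, so $U=U(1)=I$.

Now suppose $v$ has at least four nonzero entries, and let $v'$ be its part on four of them. Consider the vectors that are supported on the first three of these coordinates and are orthogonal to $v'$. They form a space of dimension at least $2$. By Lemma 6(a), it contains $v''$ with $|v''|^2=|v'|^2$.

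The reflection $\gamma=I-2\pi_{v'-v''}$ has the allowed form after clearing denominators. It sends $v'$ to $v''$ and fixes $v-v'$, so it shrinks the support of $v$. Since $\pi_v=\gamma\pi_{\gamma v}\gamma$, induction proves the claim.

### Step 3. Approximating the small rotations

*Fix $N$. There are a monomial $w=z_1z_2^j$ and a nonzero Hermitian $h\in\mathbb F[w^{\pm1}]$ with the following property. Each $\pi_v$ from Step 2 is congruent modulo $\tau^NO$ to a Hermitian projection over $A[1/(h\tau)]$.*

Write $|v|^2=f_1f_2$, where $f_1$ divides a power of $\tau$ and $f_2$ is coprime to $\tau$. Then $f_1$ has no zeros on $\mathbb T^2$, and $f_1^*$ is a unit multiple of $f_1$. Multiply $f_1$ by a monomial so that its two winding numbers vanish. Then $f_1^*/f_1$ is constant, so after scaling we have $f_1>0$ on $\mathbb T^2$. The correspondingly adjusted $f_2$ is Hermitian.

Take $N'$ so large that $\tau^{N'}/f_1\in\tau^NO$ for each of the finitely many $v$. We first find $\lambda\in O^\times$ with
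$$f_2\lambda\lambda^*\equiv1\pmod{\tau^{2N'}O}.\tag{2}$$
Modulo a prime $q\mid\tau$ with $(q^*)=(q)$, use Lemma 6(b). For a pair $(q)\ne(q^*)$, take $\lambda\equiv f_2^{-1}$ modulo $q$ and $\lambda\equiv1$ modulo $q^*$. Combine these choices by the Chinese remainder theorem in the semilocal ring $O$. If $f_2\lambda\lambda^*=1+\epsilon$, replacing $\lambda$ by $\lambda(1-\epsilon/2)$ makes the error divisible by $\epsilon^2$. Iteration gives (2).

Let $b\in A$, coprime to $\tau$, be a common denominator of all the $\lambda$. The common zeros of $b$ and $\tau$ in $(\mathbb C^\times)^2$ form a finite set disjoint from $\mathbb T^2$. For all but finitely many integers $j$, the monomial $w=z_1z_2^j$ has both of these properties:

- $|w|\ne1$ at each of those zeros;
- no prime factor of $\tau$ is a unit times a polynomial in $w$.

Fix such a $w$. Choose $h\in\mathbb F[w^{\pm1}]$ positive on the circle and vanishing at those zeros. Put $A_h=A[1/h]\subset O$. By the Nullstellensatz, $b$ is invertible modulo $\tau^{2N'}$ in $A_h$. So there is $y\in A_h^n$, supported on the support of $v$, with
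$$y\equiv\lambda v\pmod{\tau^{2N'}O}.$$

The function $y/\tau^{2N'}$ is continuous on $\mathbb T^2$, and its Fejér means have coefficients in $\mathbb F$. Subtracting $\tau^{2N'}$ times one of these means from $y$, we arrange that $|y|^2<f_1$ on $\mathbb T^2$. By (2), the positive function $(f_1-|y|^2)/\tau^{2N'}$ lies in $O\cap A_h[1/\tau]=A_h$. Clear its denominator by an even power of $h$ and apply Corollary 4(1). This gives $g_1,g_2\in A_h$ with
$$f_1-|y|^2=\tau^{2N'}(|g_1|^2+|g_2|^2).$$

Since $n\ge6$, the vector $y$ has two unused coordinates. Put $\tau^{N'}g_1$ and $\tau^{N'}g_2$ there, and call the result $\tilde v$. Then
$$|\tilde v|^2=f_1,\qquad \tilde v\equiv\lambda v\pmod{\tau^{N'}O}.$$
So $\pi_{\tilde v}$ is defined over $A[1/(h\tau)]$. By (2), the entries of $\pi_{\tilde v}-\pi_{\lambda v}$ lie in $\tau^{N'}f_1^{-1}O\subset\tau^NO$. Since $\pi_{\lambda v}=\pi_v$, the claim follows.

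### Step 4. Patching

Replace each $\pi_v$ in the factorization of $U$ by $\pi_{\tilde v}$. This gives a unitary matrix $\tilde U$ over $A[1/(h\tau)][z^{\pm1}]$. The pole orders along $\tau$ of $G_1$ and of the original factors are fixed. So for large $N$ the matrix
$$G=\tilde UG_1=G_2+(\tilde U-U)G_1$$
has coefficients in $O\cap A_h[1/\tau]=A_h$.

We have $G^*G=H$, and $G^{-1}=H^{-1}G^*$ also has coefficients in $A_h$. In the coordinates $(w,z_2,z_3)$, apply Proposition 7 with $g=G^{-1}$. Its hypotheses hold because $gG=I$ and $G^*g^{-1}=H$. This proves Theorem 3(b). ∎

## 6. Any number of variables

Write $R=R_d$. The *spectrum* of a Laurent polynomial, or of a vector of them, is the set of exponents that occur.

We first construct orthogonal local modes that have dual vectors supported in any prescribed orthant.

**Lemma 8.** *Let $a\in R^m$ have no zeros in $(\mathbb C^\times)^d$, and let $m\ge r+d+1$. There are $b_1,\dots,b_r\in R^m$ such that:*

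1. *the vectors $a,b_1,\dots,b_r$ are pairwise orthogonal;*
2. *for each $j$ and each $\varepsilon\in\{\pm1\}^d$, there is $c_{j,\varepsilon}\in\mathbb F[z_1^{\varepsilon_1},\dots,z_d^{\varepsilon_d}]^m$ with $a^*c_{j,\varepsilon}=0$ and $b_i^*c_{j,\varepsilon}=\delta_{ij}$.*

*Proof.* **A universal family.** For $1\le j\le r$, let $\xi_j$ be an element of $\bigwedge^{j+1}\mathbb F^m$ with indeterminate coordinates. Let $\xi$ list all $N$ of these coordinates, and let $\xi'$ be a second copy. Extend $*$ to $\mathcal R=R[\xi,\xi']$ by exchanging $\xi$ and $\xi'$.

Put $b_0=a$. Define $b_j\in\mathcal R^m$ by contracting $\xi_j$ with the covectors $b_0^*,\dots,b_{j-1}^*$. These vectors are pairwise orthogonal. For $j\ge1$, both $b_j$ and $b_j^*$ are homogeneous in $(\xi,\xi')$ of some degree $\delta_j\ge1$.

Put $f_j=b_j^*b_j$ and $B_j=[b_0,\dots,b_j]$. In $Y=(\mathbb C^\times)^d\times\mathbb C^{2N}$, let $Y_j$ be the open set where both $B_j$ and $B_j^*$ have rank $j+1$. We prove two statements by induction on $j$:

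- (i) $Y\setminus Y_j$ has codimension at least $d+1$.
- (ii) For each $k$, the subset of $Y_j$ where at least $k$ of $f_0,\dots,f_j$ vanish has codimension at least $\min(k,d+1)$.

For $j=0$ they hold because $Y_0=Y$ and $f_0\ne0$.

For the inductive step, consider the part of $Y_{j-1}$ where exactly $k$ of $f_0,\dots,f_{j-1}$ vanish. Its definition does not involve $(\xi_j,\xi_j')$, so fix all the other coordinates. Then $(\xi_j,\xi_j')\mapsto(b_j,b_j^*)$ is a linear surjection onto $E\times E'$, where
$$E=\{\text{columns }x:B_{j-1}^*x=0\},\qquad E'=\{\text{rows }x':x'B_{j-1}=0\}.$$
Both spaces have dimension $\kappa=m-j\ge d+1$.

The matrix $B_{j-1}^*B_{j-1}$ is diagonal with $k$ zero entries. So $E$ meets the column space of $B_{j-1}$ in dimension $k$, and $E'$ meets the row space of $B_{j-1}^*$ in dimension $k$. These intersections are the radicals of the pairing $E'\times E\to\mathbb C$.

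Failure of either rank condition defining $Y_j$ therefore imposes $\kappa-k$ further linear conditions. Since $k\le\kappa$, we have $\min(k,d+1)+\kappa-k\ge d+1$, which proves (i). If the fibre meets $Y_j$, then $k<\kappa$ and the pairing is nonzero. So $f_j=0$ imposes one further condition, which proves (ii).

**Identities that do not depend on the specialization.** Let $B=B_r$. Fix $\varepsilon$, and put $t_i=z_i^{\varepsilon_i}$ and $T=t_1\cdots t_d$. Let $\phi_1,\dots,\phi_\ell$ generate the ideal
$$\{\phi\in\mathbb F[t,\xi,\xi']:\ \phi\,\mathcal R^{r+1}\subset B^*\mathcal R^m\}.$$
Its zero set $\Delta\subset\mathbb C^d\times\mathbb C^{2N}$ is the closure of the locus in $Y$ where $B^*$ is not surjective. By (i), $\dim\Delta<2N$.

Clearing denominators, we find an integer $C\ge1$ and vectors $\gamma_{ij}\in\mathbb F[t,\xi,\xi']^m$ with
$$B^*\gamma_{ij}=T^C\phi_i\,e_j.\tag{3}$$
Here the coordinates on the right are numbered $0,\dots,r$. We can use the same $C$ for all $\varepsilon$.

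**Specialization.** Replace $\xi$ by a vector $\xi(z)$ of real Laurent polynomials with spectrum in $[-C,C]^d$, and replace $\xi'$ by $\xi(z^{-1})$. This respects $*$, so the resulting $b_j\in R^m$ satisfy (1) of the lemma. The vector
$$\Xi(t)=T^C\big(\xi(z),\xi(z^{-1})\big)$$
is polynomial in $t$. We claim that for generic coefficients its graph over $\mathbb C^d$ misses $\Delta$.

Allow complex coefficients for the moment. If $t\notin\{\pm1\}^d$, evaluation of $\Xi$ at $t$ maps the coefficient space onto $\mathbb C^{2N}$. To see this when some $t_i=0$, use the monomials $T^{C}$ and $T^{-C}$. Otherwise use $1$ and a variable $t_i$ whose value is not $\pm1$. So the pairs ($t$, coefficients) with $t\notin\{\pm1\}^d$ and $(t,\Xi(t))\in\Delta$ form a set of dimension less than that of the coefficient space. The corresponding coefficients lie in a proper algebraic subset.

At each of the finitely many $t\in\{\pm1\}^d$, real values $\xi=\xi'$ make $B^*$ the ordinary adjoint of $B$. We can choose real $\xi_j$ successively so that every $b_j\ne0$. By orthogonality, $B$ then has full rank. So these points also exclude only a proper algebraic subset of coefficients.

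Real points are Zariski dense, so one real choice works for all $\varepsilon$.

The polynomials $\phi_i(t,\Xi(t))$ now have no common zero, so they generate the unit ideal of $\mathbb F[t]$. Substitute $\Xi(t)$ into (3) and take the corresponding combination. By homogeneity, we obtain $\gamma_j\in\mathbb F[t]^m$ with
$$a^*\gamma_j=0,\qquad T^{C\delta_i}\,b_i^*\gamma_j=T^C\delta_{ij}\qquad(1\le i,j\le r).$$
Take $c_{j,\varepsilon}=T^{C(\delta_j-1)}\gamma_j$. ∎

**Proposition 9.** *Let $a\in R^m$ have no zeros in $(\mathbb C^\times)^d$, and let $m\ge2^{d-1}+d+2$. Then there is $y\in R^m$ with $a^*y=0$ and $|y|^2=1$.*

*Proof.* Put $s=2^{d-1}$ and apply Lemma 8 with $r=s+1$. The functions $f_j=|b_j|^2$ are positive on $\mathbb T^d$, since $b_j^*c_{j,\varepsilon}=1$. Rescale the $b_j$ and their duals so that $\sum_{j\le s}f_j<1$ on $\mathbb T^d$.

Let $\|\cdot\|$ be the sum of the absolute values of all coefficients, so that $\|x^*x'\|\le\|x\|\,\|x'\|$. Put $\Gamma=\max\|c_{j,\varepsilon}\|$.

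**An approximate solution.** The function $\big((1-\sum_{j\le s}f_j)/f_r\big)^{1/2}$ is smooth. Its Fourier series converges absolutely and has coefficients in $\mathbb F$. A sufficiently long partial sum $\alpha\in R$ therefore gives
$$e:=1-\sum_{j\le s}f_j-|\alpha|^2f_r,\qquad \|e\|\le\frac1{8\Gamma^2}.$$
Choose $L$ so that $e$ and all the $c_{j,\varepsilon}$ have spectrum in $Q=[-L,L]^d$. Let $\sigma_1,\dots,\sigma_s$ be the sign vectors with first entry $+1$, and set
$$y_0=\alpha b_r+\sum_{j=1}^s z^{-L\sigma_j}b_j.$$
By orthogonality, $a^*y_0=0$ and $|y_0|^2=1-e$.

**Solving on each patch.** The patches $P_j=L\sigma_j+Q$ and their negatives cover $2Q$. From each pair $\pm k$ of lattice points in $2Q$, choose a representative $k$ and a patch $P_j$ containing it. Put $x=k-L\sigma_j\in Q$, and choose $\varepsilon$ with $\varepsilon_ix_i\le0$ for all $i$. Then $\eta_k=z^xc_{j,\varepsilon}$ has spectrum in $Q$, and
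$$a^*\eta_k=0,\qquad y_0^*\eta_k=z^k,\qquad\|\eta_k\|\le\Gamma.$$

**Patching up.** Let $\mathcal H$ be the finite-dimensional real space of Hermitian $p=\sum p_kz^k\in R$ with spectrum in $2Q$. Define
$$Jp=\tfrac12p_0\eta_0+\sum_{k\ne0}p_k\eta_k,$$
summing over the chosen representatives. Then
$$a^*Jp=0,\qquad y_0^*Jp+(Jp)^*y_0=p,\qquad \|Jp\|\le\Gamma\|p\|.$$
The spectrum of $Jp$ lies in $Q$, so $|Jp|^2$ again belongs to $\mathcal H$.

The map $p\mapsto e-|Jp|^2$ sends the ball $\|p\|\le1/(4\Gamma^2)$ in $\mathcal H$ into itself, with Lipschitz constant at most $1/2$. At its fixed point,
$$|y_0+Jp|^2=1-e+p+|Jp|^2=1.$$
Take $y=y_0+Jp$. ∎

**Proof of Theorem 1(c).** First let $u\in R^n$ satisfy $|u|^2=1$, with $n\ge2^{d-1}+d+3$. The vector $u(z)$ never vanishes on $(\mathbb C^\times)^d$. The lines $\mathbb Cu(z)$ lie in an algebraic cone of dimension at most $d+1<n$, so some real unit vector lies outside this cone. After a constant orthogonal change of coordinates, that vector is $e_1$. Then $u=(u_1,a)$, where $a\in R^{n-1}$ has no zeros.

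Proposition 9 gives a unit vector $v=(0,y)$ orthogonal to both $u$ and $e_1$. The matrix
$$\big(I-(u-v)(u-v)^*\big)\big(I-(e_1-v)(e_1-v)^*\big)$$
is a product of two unitary reflections over $R$. They send $e_1$ to $v$ and then to $u$. So $u$ is the first column of a unitary matrix.

For general $V$, let $U$ be such a completion of its first column. Then $U^*V=\operatorname{diag}(1,V')$, where $V'^*V'=I$ and $n-k$ is unchanged. Induct on $k$. ∎

## 7. The remaining deductions

**Proof of Corollary 4(3).** By (T1), the range and kernel of $P$ have bases $X$ and $X'$. The matrix $[X\ X']$ is invertible over $R_d$, and $X^*X'=0$. Hence $X^*X$ is invertible over $R_d$, and its determinant is a positive constant. Theorem 3 gives $X^*X=G^*G$ with $G$ square, and therefore invertible. Take $\Psi=XG^{-1}$. ∎

**Proof of Theorem 1(a), (b).** Apply Corollary 4(3) to $P=I-VV^*$. Then $[V\ \Psi]$ is unitary. The case $d=1$ follows from $d=2$ by setting $z_2=1$. ∎

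**Proof of Corollary 2.** Put $n=|\det M|$, and let $V_0\subset V_1$ be consecutive spaces of the multiresolution analysis. An orthonormal basis of $V_1$ is given by the functions $\sqrt n\,\varphi(M(x-j)-\gamma)$, where $j\in\mathbb Z^d$ and $\gamma$ runs over representatives of $\mathbb Z^d/M\mathbb Z^d$. This identifies $V_1$ with $L^2(\mathbb T^d)^n$, and integer translations with multiplication by monomials.

By compact support, $\varphi$ corresponds to a vector $u\in R_d^n$. Orthonormality of its translates says that $|u|^2=1$.

Theorem 1 applies to $u$. For $d=3$ we have $n-1\ge7$, and for $d\ge4$ we have
$$n-1\ge2^d-1\ge2^{d-1}+d+2.$$
The other columns of a unitary completion define $n-1$ compactly supported functions whose integer translates form an orthonormal basis of $V_1\ominus V_0$. These are the required wavelets. If $\varphi$ is real, take $\mathbb F=\mathbb R$. ∎
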